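\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hW}{\widehat{W}}

\title{The Hofer--Zehnder conjecture on Liouville manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Hamiltonian diffeomorphisms of a Liouville manifold whose behavior at infinity is prescribed by an arbitrary contact Hamiltonian $h$. The contact Floer homologies of the iterates of $h$ give a lower bound for the number of periodic points. We prove that a strongly non-degenerate Hamiltonian diffeomorphism either attains this bound or has infinitely many periodic points. The only assumption on the manifold is that $2c_1$ is divisible by an integer $N\geq 3$, which holds if it is spin or if $2c_1=0$. This settles the non-degenerate Hofer--Zehnder conjecture for such manifolds. The proof uses no upper bound on the boundary depth. As an application, a non-degenerate compactly supported perturbation of a system with finitely many periodic points has either the same number of periodic points or infinitely many.
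\end{abstract}

\maketitle

\section{Introduction}

Let $(W,\lambda)$ be a Liouville domain, let $M=\partial W$ carry the contact form $\alpha=\lambda|_M$, and let $\hW=W\cup(M\times[1,\infty))$ be the completion, so that $\lambda=r\alpha$ on the conical end. A Hamiltonian $H:S^1\times\hW\to\R$, where $S^1=\R/\Z$, has \emph{slope} $h:S^1\times M\to\R$ if
\begin{equation}\label{eq:slope}
H_t(x,r)=r\cdot h_t(x)\quad\text{for all sufficiently large } r.
\end{equation}
The contact Hamiltonian $h$ is arbitrary. It may change sign, and its flow need not preserve $\alpha$. We define the Hamiltonian vector field by $d\lambda(X_H,\cdot)=-dH$ and denote its time-one map by $\phi$. The iterate $\phi^k$ is generated by $H^{\#k}_t=kH_{kt}$, whose slope is $h^{\#k}_t=kh_{kt}$. We call $\phi$ \emph{non-degenerate} if all its fixed points are non-degenerate, and \emph{strongly non-degenerate} if all its iterates are non-degenerate.

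The slope $h$ is \emph{admissible} if the Hamiltonian $r\cdot h$ has no $1$-periodic orbits in $M\times\R^+$. Any such orbit can be rescaled to a ray of fixed points of $\phi$. Hence a non-degenerate $\phi$ has admissible slope and finitely many fixed points. For admissible $h$, the Floer homology of $H$ is well defined and depends only on $h$; see \cite{MU}, and also \cite{Cant,DUZ}. It is called the contact Floer homology. We denote it by $\HF(h;\F)$, where $\F$ is the coefficient field, and we include orbits in all free homotopy classes. Put
\begin{equation}\label{eq:b}
b(h):=\sup\left\{\dim \HF(h^{\#k};\F)\ \middle|\ h^{\#k}\text{ is admissible},\ \F\text{ is a field}\right\}.
\end{equation}
A strongly non-degenerate $\phi$ with slope $h$ has at least $b(h)$ periodic points. Thus $b(h)$ is the number of periodic points that Floer theory requires.

\medskip

This paper determines what happens when there are more. Our standing assumption is that
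\begin{equation}\label{eq:G}
2c_1(W)\in N\cdot H^2(W;\Z)\quad\text{for some integer } N\geq 3.
\end{equation}
It holds if $2c_1(W)=0$, for instance for cotangent bundles and Milnor fibers. It also holds, with $N=4$, if $W$ is spin.

\subsection{Fixed points in excess}

Hofer and Zehnder \cite[p.~263]{HZ} conjectured that a Hamiltonian diffeomorphism of a closed manifold with more fixed points than the Arnold conjecture requires has infinitely many periodic points. The model case is the theorem of Franks \cite{Fr} on the two-sphere. Ginzburg and G\"urel extended the conjecture to any Hamiltonian system with a periodic orbit that is homologically unnecessary; see \cite{GG15}. Shelukhin \cite{Sh} proved it for closed monotone manifolds with semisimple quantum homology. His result was extended to the semipositive case by Atallah and Lou \cite{AL} and to toric manifolds by Bai and Xu \cite{BX}. For Reeb flows on spheres, see \cite{CGG24,CGG26}.

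On open manifolds, the question goes back to Abbondandolo's work on asymptotically linear systems in $\R^{2n}$ \cite{Ab}. G\"urel \cite{Gu} and Masci \cite{Ma} obtained results for systems that are, respectively, hyperbolic and unitary at infinity, under further hypotheses. We are not aware of an earlier result for general Liouville manifolds or general slopes. Our main theorem covers both.

\begin{Th}\label{thm:main}
Let $W$ satisfy \eqref{eq:G}. Let $H$ be a Hamiltonian with slope $h$ whose time-one map $\phi$ is non-degenerate and has $m\geq1$ fixed points. If $m>b(h)$, then $\phi$ has infinitely many periodic points.

More precisely, whatever the value of $b(h)$, there is a set $\mathcal P$ of primes of positive lower density such that every $p\in\mathcal P$ satisfies at least one of the following.
\begin{enumerate}
\item[(a)] The map $\phi$ has a periodic point of minimal period $p^j$ for some $1\leq j\leq m-1$.
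\item[(b)] For $K=p^{m-1}$, the slope $h^{\#K}$ is admissible and $\dim\HF(h^{\#K};\F_p)=m$.
\end{enumerate}
\end{Th}

The proof in \cite{Sh} plays two estimates against each other. A Smith-type inequality forces the bars of the Floer barcode to grow under iteration, while semisimplicity bounds their length. No such bound is available to us for a general slope, and we replace it by an argument with degrees. We choose the prime $p$ so that each passage from $\phi^{p^j}$ to $\phi^{p^{j+1}}$ changes the sign of all degrees modulo $N$. A non-zero entry of the Floer differential cannot survive this change, and the Smith inequality controls which new entries can appear. After $m-1$ steps the differential vanishes.

Two ingredients have precedents. The idea of following the shortest bar under iteration is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG22}. The reversal of indices at suitable iterates underlies the common index jump theorem of Long and Zhu \cite{LZ} and the index recurrence theorem of \cite{GG20}. Here it has to be arranged along several consecutive powers of one prime.

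\subsection{A dichotomy for the number of periodic points}

For strongly non-degenerate maps, Theorem~\ref{thm:main} gives an exact count in the style of Franks' theorem.

\begin{Th}\label{thm:dich}
Let $W$ satisfy \eqref{eq:G}, and let $\phi$ be the time-one map of a Hamiltonian with slope $h$. If $\phi$ is strongly non-degenerate, then it has either exactly $b(h)$ or infinitely many periodic points.
\end{Th}

Since $b(h)$ depends only on the slope, we obtain a statement that does not mention Floer homology.

\begin{Cor}\label{cor:pert}
Let $W$ satisfy \eqref{eq:G}. Let $H^0$ and $H^1$ be Hamiltonians of the form \eqref{eq:slope} that agree outside a compact set, and assume that their time-one maps $\phi_0$ and $\phi_1$ are strongly non-degenerate. If $\phi_0$ has exactly $m<\infty$ periodic points, then $\phi_1$ has either exactly $m$ or infinitely many.
\end{Cor}

There is no smallness assumption on $H^1-H^0$. Theorems~\ref{thm:main} and~\ref{thm:dich} are proved in Section~\ref{sec:proofs}, with the technical lemmas deferred to Section~\ref{sec:lemmas}.

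\subsection{Aperiodic slopes}

When the contact dynamics at infinity has no closed orbits, the iterates can be dropped from \eqref{eq:b}. The conjecture then holds in its most familiar form.

\begin{Th}\label{thm:aper}
Let $W$ satisfy \eqref{eq:G}. Let $h$ be a time-independent contact Hamiltonian whose flow on $M$ has no closed orbits, constant or not. Let $\phi$ be the time-one map of a Hamiltonian with slope $h$. If $\phi$ is non-degenerate and has more than $\dim\HF(h;\Q)$ fixed points, then it has infinitely many periodic points.
\end{Th}

Section~\ref{sec:examples} contains the proof, together with examples in which $b(h)$ can be computed.

\begin{Rem}
We record the limits of these results. (i) Nothing is proved here about degenerate fixed points. (ii) Condition \eqref{eq:G} provides a grading in which $1\neq-1$. We do not know whether it can be removed. (iii) The proof shows that the Floer differential vanishes for a suitable iterate of $\phi$. For general slopes we do not claim that $b(h)$ can be replaced by $\dim\HF(h;\F)$.
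\end{Rem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:dich}}\label{sec:proofs}

We first fix conventions. The action of a $1$-periodic orbit $\gamma$ is
\[
\A_H(\gamma)=\int_{S^1}\gamma^*\lambda-\int_0^1H_t(\gamma(t))\,dt .
\]
We identify fixed points with their orbits. The $k$-th iterate $x^k$ of a fixed point $x$ is a $1$-periodic orbit of $H^{\#k}$ with action $k\A_H(x)$. Floer complexes are defined using coherent orientations, and the differential strictly decreases the action. For an interval $I$, we write $\CF^I$ for the subquotient complex generated by the orbits with action in $I$, and $\HF^I$ for its homology.

By \eqref{eq:G}, there is a complex line bundle $L$ with $L^{\otimes N}\cong(\det T\hW)^{\otimes2}$. It defines a $\Z/N$-grading as in \cite{Se00}. Explicitly, let $\tau$ be a unitary trivialization of $T\hW$ along a non-degenerate orbit $\gamma$. It induces a trivialization of $(\det T\hW)^{\otimes 2}$ along $\gamma$. Let $w(\tau)\in\Z/N$ be the winding number of the latter relative to the $N$-th power of a trivialization of $\gamma^*L$. Then
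\begin{equation}\label{eq:degree}
|\gamma|:=\CZ(\gamma,\tau)+w(\tau)\in\Z/N
\end{equation}
does not depend on $\tau$, and the Floer differential lowers this degree by one. Here $\CZ$ is the Conley--Zehnder index, normalized so that the path $e^{2\pi i\theta t}$, $t\in[0,1]$, has index $2\lfloor\theta\rfloor+1$ for $\theta\notin\Z$.

We use the filtered Smith inequality of Shelukhin and Zhao \cite{SZ}, which extends Seidel's theorem \cite{Se15} for $p=2$. It is needed only for constant slopes.

\begin{Th}[\cite{SZ}]\label{thm:smith}
Let $p$ be a prime. Let $G$ be a Hamiltonian on $\hW$ with constant slope $a>0$, where $pa$ is not the period of a closed Reeb orbit of $\alpha$. Let $I$ be a bounded interval such that the endpoints of $pI$ are not actions of $1$-periodic orbits of $G^{\#p}$. Then
\[
\dim\HF^{I}(G;\F_p)\leq\dim\HF^{pI}(G^{\#p};\F_p).
\]
\end{Th}

No non-degeneracy assumption is required in this statement, because neither side changes under a sufficiently small compactly supported perturbation of $G$.

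\subsection{Proof of Theorem \ref{thm:main}}

It suffices to prove the second assertion. Indeed, if $m>b(h)$, then (b) fails, so (a) holds for infinitely many primes.

Let $x_1,\dots,x_m$ be the fixed points of $\phi$. By Lemma~\ref{lem:flip}, there is a set $\mathcal P$ of primes of positive lower density with the following property. For $p\in\mathcal P$, $1\leq i\leq m$ and $0\leq j\leq m-1$, the orbit $x_i^{p^j}$ is non-degenerate and
\begin{equation}\label{eq:flip}
\bigl|x_i^{p^j}\bigr|=(-1)^j|x_i|\quad\text{in }\Z/N.
\end{equation}
Fix $p\in\mathcal P$, put $K=p^{m-1}$, and assume that (a) fails. Then the only fixed points of $\phi^K$ are $x_1,\dots,x_m$. In particular, $h^{\#K}$ is admissible. We shall prove that $\dim\HF(h^{\#K};\F_p)=m$.

\medskip

\noindent\textbf{Step 1} (Reduction to a constant slope). By Lemma~\ref{lem:actions}, we may assume that the actions $a_i=\A_H(x_i)$ are distinct. This modification changes neither the slope, nor the $K$-periodic orbits, nor their degrees. Number the fixed points so that $a_1<\dots<a_m$, and put
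\[
B=K\bigl(1+\max_i|a_i|\bigr).
\]
Lemma~\ref{lem:cutoff} provides a Hamiltonian $G$ with constant slope $a>0$, where $Ka$ is not a Reeb period. It agrees with $H$ near the orbits $x_i$. For each divisor $k$ of $K$, every $1$-periodic orbit of $G^{\#k}$ other than $x_1^k,\dots,x_m^k$ has action greater than $B$. For $0\leq j\leq m-1$, put
\[
C_j:=\CF^{(-\infty,B)}\bigl(G^{\#p^j};\F_p\bigr).
\]
This complex has the basis $x_1^{p^j},\dots,x_m^{p^j}$. By Lemma~\ref{lem:compare}, the homology of $C_{m-1}$ is $\HF(h^{\#K};\F_p)$. It therefore remains to show that $C_{m-1}$ has zero differential.

\medskip

\noindent\textbf{Step 2} (The Smith inequality in windows). Let $d_j(s,t)\in\F_p$ be the coefficient of $x_s^{p^j}$ in the differential of $x_t^{p^j}$. It vanishes unless $s<t$. For $s\leq t$, let $C_j[s,t]$ be the subquotient of $C_j$ with basis $x_s^{p^j},\dots,x_t^{p^j}$. We claim that, for $j<m-1$,
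\begin{equation}\label{eq:zero}
C_j[s,t]\text{ has zero differential}\ \Longrightarrow\ C_{j+1}[s,t]\text{ has zero differential}.
\end{equation}
Choose $\eta\in(0,1)$ smaller than all the gaps $a_{i+1}-a_i$, and let $I=(a_s-\eta,a_t+\eta)$. Then
\[
C_j[s,t]=\CF^{p^jI}\bigl(G^{\#p^j};\F_p\bigr)\quad\text{for all }0\leq j\leq m-1,
\]
and the endpoints of $p^jI$ are not actions of orbits of $G^{\#p^j}$. For $j<m-1$, the number $p^{j+1}a$ is not a Reeb period, since its integer multiple $Ka$ is not. Theorem~\ref{thm:smith}, applied to $G^{\#p^j}$ and $p^jI$, gives
\[
\dim H(C_j[s,t])\leq\dim H(C_{j+1}[s,t]).
\]
Both complexes have dimension $t-s+1$. A finite-dimensional complex has zero differential exactly when its homology has full dimension. This proves \eqref{eq:zero}.

\medskip

\noindent\textbf{Step 3} (Induction). We show by induction on $j$ that
\begin{equation}\label{eq:ind}
d_j(s,t)=0\quad\text{whenever }t-s\leq j.
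\end{equation}
This is clear for $j=0$. Assume it for some $j<m-1$, and let $s<t$ satisfy $t-s\leq j+1$. By the inductive hypothesis, the only entry of the differential of $C_j[s,t]$ that can be non-zero is $d_j(s,t)$.

If $d_j(s,t)=0$, then $C_j[s,t]$ has zero differential, and \eqref{eq:zero} gives $d_{j+1}(s,t)=0$.

If $d_j(s,t)\neq0$, then $|x_t^{p^j}|-|x_s^{p^j}|=1$. By \eqref{eq:flip},
\[
\bigl|x_t^{p^{j+1}}\bigr|-\bigl|x_s^{p^{j+1}}\bigr|=-1 .
\]
Since $N\geq3$, we have $-1\neq1$ in $\Z/N$. Hence $d_{j+1}(s,t)=0$ for degree reasons.

This proves \eqref{eq:ind}. For $j=m-1$, it says that the differential of $C_{m-1}$ vanishes. Therefore (b) holds. \qed

\subsection{Proof of Theorem \ref{thm:dich}}

Suppose that $\phi$ has exactly $m<\infty$ periodic points. For each $k$, the Floer complex of $H^{\#k}$ has at most $m$ generators, so $b(h)\leq m$. If $m=0$, there is nothing more to prove.

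Otherwise, let $q$ be a common period of all periodic points. Then $\phi^q$ is non-degenerate, has $m$ fixed points, and has no other periodic points. Apply Theorem~\ref{thm:main} to $H^{\#q}$. Alternative (a) is impossible, so
\[
m=\dim\HF(h^{\#qK};\F_p)\leq b(h)
\]
for suitable $p$ and $K$. Thus $m=b(h)$. \qed

\medskip

Corollary~\ref{cor:pert} follows at once, because $H^0$ and $H^1$ have the same slope.

\section{Proof of Theorem \ref{thm:aper} and examples}\label{sec:examples}

\subsection{Proof of Theorem \ref{thm:aper}}

We use the following result of Uljarevi\'c and Zhang \cite[Theorem~1.1]{UZ}. If $h^s$, $s\in[0,1]$, is a smooth family of contact Hamiltonians whose contact flows have no $1$-periodic orbits, then $\HF(h^0)\cong\HF(h^1)$. The isomorphism comes from an identification of Floer complexes, so it holds with any coefficients.

For every $k\geq1$, the family $(1+s(k-1))h$ satisfies this hypothesis and joins $h$ to $kh=h^{\#k}$. Hence $\HF(h^{\#k};\F_p)\cong\HF(h;\F_p)$. The integral Floer complex of $\phi$ is free of finite rank, so
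\[
\dim\HF(h;\F_p)=\dim\HF(h;\Q)
\]
for all but finitely many $p$. For these primes, alternative (b) of Theorem~\ref{thm:main} fails. Therefore (a) holds for infinitely many primes. \qed

\subsection{Examples}

By Theorem~\ref{thm:dich}, a single strongly non-degenerate system with finitely many periodic points determines $b(h)$. In each example below we find such a system. In particular, both alternatives of the dichotomy are relevant for these slopes.

\begin{Ex}[Cotangent lifts]
Let $Q$ be a closed manifold and let $W$ be its unit codisk bundle. The tangent bundle of $T^*Q$ is the complexification of a real bundle, so $2c_1(W)=0$. Let $f$ be the time-one map of a $1$-periodic vector field $Y_t$ on $Q$. Assume that $f$ has exactly $m<\infty$ periodic points, and that none of their multipliers is a root of unity.

The Hamiltonian $H^0_t(q,\xi)=\xi(Y_t(q))$ has the form \eqref{eq:slope} and generates the cotangent lift of $f$. A point $(q,\xi)$ is $k$-periodic exactly when $f^k(q)=q$ and $\xi$ is fixed by the transpose of $A=Df^k(q)$. The second condition forces $\xi=0$. The linearization at $(q,0)$ is $A\oplus (A^{T})^{-1}$. Thus the lift is strongly non-degenerate and has $m$ periodic points, and $b(h)=m$.

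Consequently, a non-degenerate Hamiltonian diffeomorphism generated by a Hamiltonian equal to $H^0$ outside a compact set has infinitely many periodic points as soon as it has more than $m$ fixed points. If $Y$ is the gradient of a Morse function, then $m$ is the number of its critical points. So the threshold is not determined by the topology of $Q$. If $Y$ is time-independent and has no zeros or closed orbits, then $m=0$ and any fixed point is in excess.
\end{Ex}

\begin{Ex}[Circle actions]
Let $W$ satisfy \eqref{eq:G}. Suppose that $S^1$ acts on $W$, preserves $\lambda$, and has only isolated fixed points, all in the interior. The number of fixed points is the Euler characteristic $\chi(W)$. The action extends to $\hW$. If $\zeta$ is its generating vector field, then the moment map $\lambda(\zeta)$ has the form \eqref{eq:slope}. It need not be proper or bounded below.

For irrational $\theta$, the periodic points of the time-one map of $\theta\lambda(\zeta)$ are the fixed points of the action. They are strongly non-degenerate, since the weights are non-zero integers. Hence a strongly non-degenerate Hamiltonian diffeomorphism generated by a Hamiltonian equal to $\theta\lambda(\zeta)$ at infinity has either exactly $\chi(W)$ or infinitely many periodic points.
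\end{Ex}

\begin{Ex}[Euclidean space]
If $W$ is the ball in $\R^{2n}$, then $r=|z|^2$. Condition \eqref{eq:slope} says that $H$ is positively homogeneous of degree two at infinity. For a quadratic form none of whose Floquet multipliers is a root of unity, the origin is the only periodic point and $b(h)=1$. Theorem~\ref{thm:main} applies equally when the homogeneous part is not a quadratic form.
\end{Ex}

\section{Technical lemmas}\label{sec:lemmas}

We now prove the lemmas used in Section~\ref{sec:proofs}. The first three modify the Hamiltonian. The last three concern indices.

Let $R$ be the Reeb vector field of $\alpha$. For a Hamiltonian $F_t(x,r)=r\cdot g_t(x,r)$ on $M\times\R^+$, evaluating $d\lambda(X_F,\cdot)=-dF$ on $R$ and on $r\partial_r$ gives
\begin{equation}\label{eq:two}
dr(X_F)=-r\,dg_t(R),\qquad \lambda(X_F)-F=r^2\partial_rg_t .
\end{equation}
Put $C=\max|dh_t(R)|$. Suppose that $g$ is a convex combination of $h$ and a constant, with coefficients depending only on $r$. Then the first identity shows that every trajectory satisfies
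\begin{equation}\label{eq:radial}
|\ln r(t)-\ln r(t')|\leq C|t-t'|;
\end{equation}
compare \cite[Lemma~4.1]{UZ}.

In Lemmas~\ref{lem:actions}--\ref{lem:compare}, we assume that $H=r\cdot h$ for $r\geq r_H$. We also assume that the only fixed points of $\phi^K$ are the fixed points $x_1,\dots,x_m$ of $\phi$, and that they are non-degenerate for $\phi^K$. In particular, $r\cdot h$ has no $K$-periodic orbits in $M\times\R^+$.

\begin{Lemma}\label{lem:actions}
There is a Hamiltonian $H'$ with slope $h$ such that:
\begin{enumerate}
\item $H'-H$ is locally constant near the graphs of $x_1,\dots,x_m$ in $S^1\times\hW$;
\item $H'$ and $H$ have the same $K$-periodic orbits;
\item the actions $\A_{H'}(x_i)$ are distinct.
\end{enumerate}
\end{Lemma}

\begin{proof}
The graphs are pairwise disjoint circles. Choose a compactly supported function $f$ on $S^1\times\hW$ that equals $i$ near the graph of $x_i$. Increase $r_H$ so that $f=0$ for $r\geq r_H$. Put $H^\varepsilon=H+\varepsilon f$. Then $\A_{H^\varepsilon}(x_i)=\A_H(x_i)-\varepsilon i$, and these numbers are distinct for all small $\varepsilon>0$.

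By \eqref{eq:radial}, a $K$-periodic orbit of $H^\varepsilon$ that meets $\{r>e^{CK}r_H\}$ stays in $\{r>r_H\}$. It would then be a $K$-periodic orbit of $r\cdot h$, which is impossible. So all $K$-periodic orbits of $H^\varepsilon$ lie in a compact set independent of $\varepsilon$.

Consider a sequence of such orbits with $\varepsilon\to0$. A subsequence converges uniformly to a $K$-periodic orbit of $H$, that is, to the $K$-fold cover of some $x_i$. Its terms eventually lie in the neighborhood where $X_{H^\varepsilon}=X_H$. They are then orbits of $H$, and hence equal to that cover. Thus (2) holds for all small $\varepsilon$, and we take $H'=H^\varepsilon$.
\end{proof}

The next lemma interpolates between $h$ and a constant slope far out on the conical end. Unlike the interpolation in \cite{UZ}, this one may create periodic orbits. However, it creates them only at large action.

\begin{Lemma}\label{lem:cutoff}
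For every $B>0$, there is a Hamiltonian $G\geq H$ such that:
\begin{enumerate}
\item $G$ has constant slope $a>\max\{0,\max h\}$, and $Ka$ is not a Reeb period;
\item $G=H$ near the orbits $x_1,\dots,x_m$;
\item for every divisor $k$ of $K$, each $1$-periodic orbit of $G^{\#k}$ other than $x_1^k,\dots,x_m^k$ has action greater than $B$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The set of Reeb periods has measure zero, so we can choose $a$ as in (1). Let $\mu:\R^+\to[0,1]$ be smooth, with $\mu=0$ on $(0,1]$, $\mu'>0$ on $(1,2)$, and $\mu=1$ on $[2,\infty)$. For $\rho>0$, define a Hamiltonian on $M\times\R^+$ by
\[
F^\rho_t(x,r)=r\cdot\Bigl(h_t(x)+\mu(r/\rho)\bigl(a-h_t(x)\bigr)\Bigr).
\]

Consider first $F^1$. On $\{r\leq1\}$ its vector field is that of $r\cdot h$, and on $\{r\geq2\}$ it is that of $ar$. Neither of these has a $K$-periodic orbit. Hence every $K$-periodic orbit of $F^1$ meets $\{1<r<2\}$. By \eqref{eq:radial}, the set of these orbits is compact. By \eqref{eq:two}, the action of such an orbit $(x(t),r(t))$ equals
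\[
\int_0^K r(t)^2\,\mu'(r(t))\,\bigl(a-h_t(x(t))\bigr)\,dt>0 .
\]
So there is $c>0$ such that all these actions are at least $c$.

The map $(x,r)\mapsto(x,\rho r)$ conjugates the flow of $F^1$ to that of $F^\rho$ and multiplies actions by $\rho$. Therefore every $K$-periodic orbit of $F^\rho$ has action at least $c\rho$.

Now choose $\rho>\max\{e^{CK}r_H,\,KB/c\}$ so large that the orbits $x_i$ do not meet $\{r\geq\rho\}$. Let $G=F^\rho$ on $\{r\geq r_H\}$ and $G=H$ elsewhere. Then $G\geq H$, and (1) and (2) hold.

A $K$-periodic orbit of $G$ that avoids $\{r>\rho\}$ is an orbit of $H$, so it is a cover of some $x_i$. One that meets $\{r>\rho\}$ stays in $\{r>r_H\}$ by \eqref{eq:radial}. It is then an orbit of $F^\rho$, and its action is at least $c\rho>KB$. Finally, let $k$ divide $K$. The $(K/k)$-fold cover of a $k$-periodic orbit is $K$-periodic, and its action is $K/k$ times that of the orbit. This gives (3).
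\end{proof}

\begin{Lemma}\label{lem:compare}
Assume that the actions $a_i=\A_H(x_i)$ satisfy $a_1<\dots<a_m$ and that $B>K\max_i|a_i|$. Let $G$ be as in Lemma~\ref{lem:cutoff}. Then, for every field $\F$,
\[
\HF(h^{\#K};\F)\cong\HF^{(-\infty,B)}(G^{\#K};\F).
\]
\end{Lemma}

\begin{proof}
Let $\sigma:\R\to[0,1]$ be non-decreasing, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. The homotopy $(1-\sigma)H^{\#K}+\sigma G^{\#K}$ is non-decreasing, and so are its slopes. By the maximum principle of \cite{MU}, it defines a continuation map.

A solution of the continuation equation from $x_t^K$ to an orbit $y$ of $G^{\#K}$ has energy at most $Ka_t-\A_{G^{\#K}}(y)$. Hence $y$ has action less than $B$, and $y=x_s^K$ for some $s\leq t$. The same estimate shows that orbits of action greater than $B$, which may be degenerate, play no role in breaking. We thus obtain a chain map
\[
\CF(H^{\#K};\F)\longrightarrow\CF^{(-\infty,B)}(G^{\#K};\F),
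\]
which is triangular in the bases $x_1^K,\dots,x_m^K$.

If $s=t$, the energy is zero, so the solution is the constant one at $x_t^K$. It is regular, because the orbit is non-degenerate and the homotopy is constant near it. The diagonal entries are therefore $\pm1$, and the chain map is an isomorphism.
\end{proof}

The next lemma is a form of the classical iteration formula for the Conley--Zehnder index; see \cite{Lo}.

\begin{Lemma}\label{lem:iter}
Let $x$ be a non-degenerate fixed point of $\phi$. There are numbers $\theta_1,\dots,\theta_d\in(0,1)$, with $d\geq0$, and an integer $c$ with the following property. If none of the $k\theta_l$ is an integer, then $x^k$ is non-degenerate and
\begin{equation}\label{eq:iter}
|x^k|=kc+\sum_{l=1}^d\bigl(2\lfloor k\theta_l\rfloor+1\bigr)\quad\text{in }\Z/N .
\end{equation}
\end{Lemma}

\begin{proof}
Choose a trivialization $\tau$ along $x$, and let $\Phi$ be the resulting path of symplectic matrices. Write $\Phi(1)=S\exp Z$, where $S$ is semisimple and symplectic, and $Z$ is a nilpotent element of the symplectic Lie algebra commuting with $S$. The matrices $S\exp(sZ)$ all have the same spectrum. We may therefore deform $\Phi$ so that $\Phi(1)=S$, without changing the index of any non-degenerate iterate.

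After a symplectic conjugation, $S$ is the direct sum of planar rotations through angles $2\pi\theta_l$, with $\theta_l\in(0,1)$, and of a matrix with no eigenvalue on the unit circle. Up to homotopy with fixed ends, $\Phi$ is then the product of a loop and a direct sum of paths. The summands are the paths $e^{2\pi i\theta_lt}$ and one path with hyperbolic endpoint.

The loop and the hyperbolic path contribute to the index of the $k$-th iterate linearly in $k$. The path $e^{2\pi i\theta_lt}$ contributes $2\lfloor k\theta_l\rfloor+1$. Finally, the $k$-fold cover of $\tau$ has winding number $kw(\tau)$. Now \eqref{eq:iter} follows from \eqref{eq:degree}.
\end{proof}

To choose the primes, we use Vinogradov's equidistribution theorem in the form proved by Rhin \cite{Rh}. Write $e(u)=e^{2\pi iu}$, and let $\pi(X)$ be the number of primes up to $X$. If a real polynomial $P$ has an irrational coefficient other than its constant term, then
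\begin{equation}\label{eq:vino}
\sum_{p\leq X}e(P(p))=o(\pi(X)),
\end{equation}
where the sum is over primes.

\begin{Lemma}\label{lem:primes}
Let $\omega$ be an element of a torus $\mathbb T$, let $U$ be a neighborhood of $0$ in $\mathbb T$, and let $J\geq1$. The set of primes $p$ such that
\[
\bigl(p^j-(-1)^j\bigr)\,\omega\in U\quad\text{for all }1\leq j\leq J
\]
has positive lower density among the primes.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the closure of $\Z\omega$, let $\Omega_0$ be its identity component, and let $q$ be the index of $\Omega_0$ in $\Omega$. Then $q\omega\in\Omega_0$. For $p\equiv-1\pmod q$, we therefore have
\[
v(p):=\Bigl(\bigl(p^j-(-1)^j\bigr)\omega\Bigr)_{j=1}^J\in\Omega_0^J .
\]
The primes in this progression have positive density. It suffices to prove that $v(p)$ is equidistributed in $\Omega_0^J$ as $p$ runs through them.

Let $\chi$ be a non-trivial character of $\Omega_0^J$. It is the restriction of a character $(\chi_1,\dots,\chi_J)$ of $\mathbb T^J$. Write $\chi_j(\omega)=e(c_j)$. If $c_j$ is rational, then $\chi_j$ takes finitely many values on $\Omega$, and so it is trivial on the connected group $\Omega_0$. Hence some $c_j$ is irrational. We have
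\[
\chi(v(p))=e(P(p)),\qquad P(Y)=\sum_{j=1}^Jc_j\bigl(Y^j-(-1)^j\bigr),
\]
and therefore
\[
\sum_{\substack{p\leq X\\ p\equiv-1\ (\mathrm{mod}\ q)}}\chi(v(p))
=\frac1q\sum_{\ell=0}^{q-1}\ \sum_{p\leq X}e\Bigl(P(p)+\frac{\ell(p+1)}q\Bigr).
\]
Each polynomial on the right still has an irrational non-constant coefficient. By \eqref{eq:vino}, the sum is $o(\pi(X))$. Weyl's criterion finishes the proof.
\end{proof}

\begin{Lemma}\label{lem:flip}
Let $x_1,\dots,x_m$ be non-degenerate fixed points of $\phi$, and let $J\geq0$. There is a set $\mathcal P$ of primes of positive lower density such that, for all $p\in\mathcal P$, $1\leq i\leq m$ and $0\leq j\leq J$, the orbit $x_i^{p^j}$ is non-degenerate and
\[
\bigl|x_i^{p^j}\bigr|=(-1)^j|x_i|\quad\text{in }\Z/N .
\]
\end{Lemma}

\begin{proof}
The case $J=0$ is trivial, so let $J\geq1$. Let $\theta_1,\dots,\theta_D$ be all the numbers that Lemma~\ref{lem:iter} assigns to $x_1,\dots,x_m$. Choose $\delta\in(0,1)$ smaller than every $\theta_l$ and every $1-\theta_l$. Apply Lemma~\ref{lem:primes} to
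\[
\omega=\frac1N(1,\theta_1,\dots,\theta_D)\in(\R/\Z)^{D+1},
\]
with $U$ the open cube of half-width $\delta/N$ centered at $0$. Let $\mathcal P$ be the resulting set of primes.

Let $p\in\mathcal P$ and $k=p^j$, with $1\leq j\leq J$. The first coordinate shows that $k\equiv(-1)^j\pmod N$. The other coordinates show that $k\theta_l$ is at distance less than $\delta$ from $(-1)^j\theta_l+N\Z$. Thus
\[
k\theta_l\in(0,1)+N\Z\ \text{ for even }j,\qquad k\theta_l\in(-1,0)+N\Z\ \text{ for odd }j.
\]
In both cases, $k\theta_l\notin\Z$ and $2\lfloor k\theta_l\rfloor+1\equiv(-1)^j\pmod N$.

Let $c$ and $d$ be the integers attached to $x_i$ by Lemma~\ref{lem:iter}. That lemma shows that $x_i^k$ is non-degenerate and that $|x_i^k|=(-1)^j(c+d)$. The case $k=1$ of \eqref{eq:iter} gives $|x_i|=c+d$. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} A.~Abbondandolo, \emph{Morse theory for Hamiltonian systems}, Research Notes in Mathematics 425, Chapman \& Hall/CRC, 2001.

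\bibitem{AL} M.~S.~Atallah and H.~Lou, \emph{On the Hofer--Zehnder conjecture for semipositive symplectic manifolds}, arXiv preprint, 2023.

\bibitem{BX} S.~Bai and G.~Xu, \emph{Franks' dichotomy for toric manifolds, Hofer--Zehnder conjecture, and pseudo-rotations beyond spheres}, arXiv preprint, 2023.

\bibitem{Cant} D.~Cant, \emph{Shelukhin's Hofer distance and a symplectic cohomology barcode for contactomorphisms}, arXiv preprint, 2023.

\bibitem{CGG22} E.~\c{C}ineli, V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{Another look at the Hofer--Zehnder conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem{CGG24} E.~\c{C}ineli, V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures}, arXiv:2410.13093.

\bibitem{CGG26} E.~\c{C}ineli, V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{On the Hofer--Zehnder conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

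\bibitem{DUZ} D.~Djordjevi\'c, I.~Uljarevi\'c and J.~Zhang, \emph{Quantitative contact Hamiltonian dynamics}, J. Topol. Anal. (2026), doi:10.1142/S1793525326500421.

\bibitem{Fr} J.~Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. \textbf{108} (1992), 403--418.

\bibitem{GG15} V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{The Conley conjecture and beyond}, Arnold Math. J. \textbf{1} (2015), 299--337.

\bibitem{GG20} V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{Lusternik--Schnirelmann theory and closed Reeb orbits}, Math. Z. \textbf{295} (2020), 515--582.

\bibitem{Gu} B.~Z.~G\"urel, \emph{Periodic orbits of Hamiltonian systems linear and hyperbolic at infinity}, Pacific J. Math. \textbf{271} (2014), 159--182.

\bibitem{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Lo} Y.~Long, \emph{Index theory for symplectic paths with applications}, Progress in Mathematics 207, Birkh\"auser, 2002.

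\bibitem{LZ} Y.~Long and C.~Zhu, \emph{Closed characteristics on compact convex hypersurfaces in $\R^{2n}$}, Ann. of Math. (2) \textbf{155} (2002), 317--368.

\bibitem{Ma} L.~Masci, \emph{A Poincar\'e--Birkhoff theorem for asymptotically unitary Hamiltonian diffeomorphisms}, arXiv preprint, 2024.

\bibitem{MU} W.~J.~Merry and I.~Uljarevi\'c, \emph{Maximum principles in symplectic homology}, Israel J. Math. \textbf{229} (2019), 39--65.

\bibitem{Rh} G.~Rhin, \emph{Sur la r\'epartition modulo 1 des suites $f(p)$}, Acta Arith. \textbf{23} (1973), 217--248.

\bibitem{Se00} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000), 103--149.

\bibitem{Se15} P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. \textbf{25} (2015), 942--1007.

\bibitem{Sh} E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. (2) \textbf{195} (2022), 775--839.

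\bibitem{SZ} E.~Shelukhin and J.~Zhao, \emph{The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. \textbf{19} (2021), 1101--1188.

\bibitem{UZ} I.~Uljarevi\'c and J.~Zhang, \emph{Hamiltonian perturbations in contact Floer homology}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\end{thebibliography}

\end{document}
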